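\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vect}{vec}
\DeclareMathOperator{\Ball}{Ball}

\title{Orthogonal Vectors Is the Barrier to Approximating\\ Graph Diameter and Eccentricities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Diameter of an $m$-edge graph can be $3/2$-approximated in $\tO(m^{3/2})$ time and $2$-approximated in near-linear time. The evidence that these algorithms and their counterparts for Eccentricities are optimal was derived from the Strong Exponential Time Hypothesis, through the $k$-Orthogonal Vectors conjectures for all $k$. That hypothesis has recently been announced to be false. We ask which assumption the optimality of these algorithms depends on. Our answer is the ordinary Orthogonal Vectors (OV) conjecture, the weakest of the family.

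First, the OV conjecture is \emph{necessary}. If it fails, then in undirected weighted graphs there are truly subquadratic algorithms with ratio below $3/2$ for Diameter, below $5/3$ for Eccentricities, and below $2$ for $S$-$T$ Diameter. Together with known reductions, this makes each of the three thresholds equivalent to the conjecture.

Second, the OV conjecture is \emph{sufficient} for lower bounds that previously needed $k$-OV with $k\geq 3$. It implies that a $(5/3-\eps)$-approximation of undirected Diameter takes $m^{3/2-o(1)}$ time, and that no $(2-\eps)$-approximation runs in $m^{1+o(1)}$ time. It also implies the full $k$-OV tradeoffs for Eccentricities and for directed Diameter, with the same ratios and exponents.

An unconditional consequence is that a polynomial speedup of the $3/2$-approximation, or any improvement in the ratio of the linear-time $2$-approximation, would break the ratio $3/2$ in truly subquadratic time.
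\end{abstract}

\section{Introduction}

The Eccentricity of a vertex is its largest distance to another vertex, and the Diameter of a graph is the largest Eccentricity. Given vertex sets $S$ and $T$, the $S$-$T$ Diameter is the largest distance from a vertex of $S$ to a vertex of $T$. In a sparse graph with $m$ edges, all known exact algorithms for these parameters take $m^{2-o(1)}$ time, so one turns to approximation.

A single shortest-path computation to and from a vertex gives a $2$-approximation for Diameter. Work starting with Aingworth et al.~\cite{ACIM99} led to $\tO(m^{3/2})$ time algorithms for undirected graphs with ratio $3/2$ for Diameter, $5/3$ for Eccentricities and $2$ for $S$-$T$ Diameter~\cite{RV13,CLR14,BRSVW18}. Eccentricities also have a $(2+\delta)$-approximation in $\tO(m/\delta)$ time~\cite{BRSVW18}.

The ratios $3/2$, $5/3$ and $2$ cannot be improved in truly subquadratic time unless the Orthogonal Vectors (OV) conjecture fails~\cite{RV13,AVW16,BRSVW18}. Backurs, Roditty, Segal, Vassilevska Williams and Wein~\cite{BRSVW18} were the first to show that the running times are optimal as well. Their reductions, and the later ones that reach ratio $2-1/k$ for Diameter~\cite{Li21,DW21,Bon21,DLV21}, start from the $k$-OV problem. The time $m^{3/2}$ uses $k=3$, and the optimality of the near-linear time algorithms uses unboundedly large $k$.

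The $k$-OV conjectures form a sequence of assumptions, each implying the previous one, and no converse implication is known. This mattered little while all of them followed from the Strong Exponential Time Hypothesis (SETH)~\cite{Wil05}. In the autumn of 2026, however, subexponential algorithms for bounded-width SAT were announced, refuting SETH (\cite{Ope26}; see \cite{CMZ26} for an account). As far as we know, OV and $k$-OV remain open, but they have lost this common support. None of our results depends on that announcement.

\subsection{Our contributions}

\begin{center}
{\bf Main Question:} {\em What must be assumed for the known approximation algorithms\\ for Diameter and Eccentricities to be optimal?}
\end{center}

We show that the OV conjecture is necessary for the optimality of the ratios, and sufficient for the optimality of the running times. Table~\ref{tab} lists the results.

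\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
\bf Problem & \bf Ratio & \bf Time bound & \bf Previously\\ \hline
\multicolumn{4}{|l|}{\bf Lower bounds equivalent to the OV conjecture (Theorem~\ref{thm:equiv})}\\ \hline
Undirected Diameter & $3/2-\eps$ & $m^{2-o(1)}$ & implied by OV \cite{RV13}\\
Undirected Eccentricities & $5/3-\eps$ & $m^{2-o(1)}$ & implied by OV \cite{AVW16}\\
Undirected $S$-$T$ Diameter & $2-\eps$ & $m^{2-o(1)}$ & implied by OV \cite{BRSVW18}\\ \hline
\multicolumn{4}{|l|}{\bf Lower bounds implied by the OV conjecture (Theorem~\ref{thm:lower})}\\ \hline
Undirected Diameter & $5/3-\eps$ & $m^{3/2-o(1)}$ & from $3$-OV \cite{Li21}\\
Undirected Diameter & $2-\eps$ & $m^{1+\Omega_\eps(1)}$ & from $k$-OV, $k\approx 1/\eps$ \cite{DLV21}\\
Directed Diameter & $2-\frac1k-\eps$ & $m^{1+\frac1{k-1}-o(1)}$ & from $k$-OV \cite{Li21,DW21}\\
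Undirected Eccentricities & $2-\frac1{2k-1}-\eps$ & $m^{1+\frac1{k-1}-o(1)}$ & from $k$-OV \cite{BRSVW18}\\ \hline
\end{tabular}
\caption{Our results. Each row is a statement about every $\eps>0$.}\label{tab}
\end{table}

\paragraph{The conjecture is necessary.}
Our first result reverses the known reductions. It turns any truly subquadratic algorithm for OV into algorithms for arbitrary undirected graphs that pass all three thresholds.

\begin{theorem}[The thresholds are equivalent to OV]\label{thm:equiv}
The following are equivalent. In (b)--(d) the graphs are undirected, and each statement may be read either for unweighted graphs or for graphs with nonnegative weights.
\begin{enumerate}
\item[(a)] The OV conjecture is false.
\item[(b)] For some $\eps,\delta>0$, Diameter has a $(3/2-\eps)$-approximation in $O(m^{2-\delta})$ time.
\item[(c)] For some $\eps,\delta>0$, all Eccentricities have a $(5/3-\eps)$-approximation in $O(m^{2-\delta})$ time.
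\item[(d)] For some $\eps,\delta>0$, $S$-$T$ Diameter has a $(2-\eps)$-approximation in $O(m^{2-\delta})$ time.
\end{enumerate}
\end{theorem}

Thus any hypothesis that implies the optimality of one of these ratios also implies the OV conjecture.

\paragraph{The conjecture is sufficient.}
To our knowledge, OV alone was not known to exclude even a linear-time $3/2$-approximation for Diameter. We show that it excludes every ratio below $2$.

\begin{theorem}[Tradeoffs from OV]\label{thm:lower}
Under the OV conjecture, the following hold in unweighted graphs for every $\eps>0$ and every integer $k\geq2$.
\begin{enumerate}
\item A $(5/3-\eps)$-approximation of undirected Diameter requires $m^{3/2-o(1)}$ time.
\item There is $\delta=2^{-O(1/\eps^2)}>0$ such that no $(2-\eps)$-approximation of undirected Diameter runs in $O(m^{1+\delta})$ time.
\item A $(2-\frac1k-\eps)$-approximation of directed Diameter requires $m^{1+1/(k-1)-o(1)}$ time.
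\item A $(2-\frac1{2k-1}-\eps)$-approximation of undirected Eccentricities requires $m^{1+1/(k-1)-o(1)}$ time.
\end{enumerate}
\end{theorem}

In particular, under OV the $3/2$-approximation for Diameter and the $5/3$-approximation for Eccentricities need their $m^{3/2}$ time, and the near-linear time algorithms cannot go below ratio $2$. The two theorems combine into a statement with no hypothesis.

\begin{corollary}\label{cor}
Suppose that the Diameter of undirected unweighted graphs has a $3/2$-approximation in $O(m^{3/2-\delta})$ time, or a $(2-\eps)$-approximation in $m^{1+o(1)}$ time, for some $\eps,\delta>0$. Then statements (b)--(d) of Theorem~\ref{thm:equiv} hold, even for weighted graphs.
\end{corollary}

\paragraph{What we do not prove.}
The exponent in part 2 of Theorem~\ref{thm:lower} is much smaller than the $1+\Theta(\eps)$ that \cite{DLV21} obtain from $k$-OV. We do not derive from OV the $(3-\eps)$ lower bound of \cite{BRSVW18} for $S$-$T$ Diameter. Theorem~\ref{thm:equiv} concerns only undirected graphs and the quadratic barrier. We also do not close the gap between the lower bounds and the algorithms of \cite{CGR16}.

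\subsection{Related work}\label{sec:rel}

Cairo, Grossi and Rizzi~\cite{CGR16} gave an almost $(2-2^{-k})$-approximation for undirected Diameter in $\tO(mn^{1/(k+1)})$ time, and \cite{KRQV26} derandomized it. Abboud, Dalirrooyfard, Li and Vassilevska Williams~\cite{ADLV23} gave a tradeoff for directed graphs.

Gao, Impagliazzo, Kolokolova and Williams~\cite{GIKW17} proved that OV is complete for first-order properties of sparse structures. This covers deciding whether the Diameter is at most $2$. It gives no subquadratic algorithm when shortest paths have many edges, which is the case Theorem~\ref{thm:equiv} has to handle. Chen and Williams~\cite{CW19} found geometric problems equivalent to OV in logarithmic dimension.

We borrow several ideas. Paths that exchange the entries of a tuple one at a time come from \cite{BRSVW18}. Back edges in the directed construction appear in \cite{Li21,DW21}, and Section~\ref{sec:35} adapts Li's $3$ versus $5$ instance. Vertices that hold several partial tuples are close in spirit to the configurations of \cite{DLV21}. Our algorithms use the labels of Thorup and Zwick~\cite{TZ05}, balls grown up to the nearest sampled vertex as in \cite{ACIM99,PR10,AG13}, hashing of sparse sets as in \cite{GIKW17}, and the self-reduction of \cite{VW10,AVW16}.

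The lower bounds have two new ingredients. We cut the \emph{indices} of two vectors into interleaved pieces. For undirected Diameter, we also let the sizes of these pieces grow geometrically.

\subsection{Organization}
Section~\ref{sec:base} builds the graph behind our lower bounds. Section~\ref{sec:ecc} applies it to Eccentricities and Section~\ref{sec:diam} to Diameter, which proves Theorem~\ref{thm:lower}. Section~\ref{sec:alg} contains the algorithms and the proof of Theorem~\ref{thm:equiv}.

\section{Preliminaries}

Graphs have $n$ vertices, $m$ edges and no isolated vertices. We write $\dist(u,v)$ for the distance from $u$ to $v$, and $\ecc(u)=\max_v\dist(u,v)$. A $c$-approximation of $X$ is a number in $[X/c,X]$. Algorithms run on a word-RAM and may be randomized with bounded error. The notation $\tO$ hides polylogarithmic factors.

In the OV problem we are given lists $A,B$ of $N$ vectors in $\{0,1\}^d$ each. A \emph{solution} is a pair $a\in A$, $b\in B$ with no coordinate $c$ such that $a[c]=b[c]=1$. The \emph{OV conjecture} states that for no $\delta>0$ can the existence of a solution be decided in $N^{2-\delta}\poly(d)$ time. This is the moderate-dimension form~\cite{GIKW17}, which is implied by the form with $d=O(\log N)$.

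All our lower bounds pass through the next lemma.

\begin{lemma}\label{lem:transfer}
Fix positive integers $\alpha,\beta$ and $x<y$, and let $E=\alpha+\beta$. Suppose that every OV instance with $|A|=q^\alpha$ and $|B|=q^\beta$ can be turned, in $q^{E-1}\poly(d)$ time, into a graph in which some parameter is at most $x$ if there is no solution and at least $y$ otherwise. Under the OV conjecture, for all $\eps,\delta>0$, this parameter has no $(y/x-\eps)$-approximation in $O(m^{1+1/(E-1)-\delta})$ time.
\end{lemma}

\begin{proof}
Such an algorithm decides these instances in $q^{E-\delta'}\poly(d)$ time for some $\delta'>0$. Given lists of $N$ vectors, set $q=\lceil N^{1/E}\rceil$. Cut $A$ into groups of size $q^\alpha$ and $B$ into groups of size $q^\beta$, filling the last groups with repeated vectors. Run the algorithm $O(\log N)$ times on each of the $O(N^2/q^E)$ pairs of groups, taking a majority. The total time is $\tO(N^{2-\delta'/E})\poly(d)$.
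\end{proof}

In our constructions only an instance with a solution can give a disconnected graph. The algorithm may therefore be assumed to run on connected inputs only.

\section{The base construction}\label{sec:base}

\subsection{Warm-up: Interleaving the indices}

The reduction of \cite{RV13} joins each vector to the coordinates in which it is $1$. Then $a$ and $b$ are at distance $2$ unless they are orthogonal. The reductions from $k$-OV obtain larger gaps from longer paths. A path exchanges the members of a $k$-tuple of vectors one at a time, and no vertex or edge holds more than $k-1$ of them.

With only two vectors, we cut their indices into $k$ pieces and exchange the pieces instead. The difficulty is that part of an index says nothing about the bits of the vector. We therefore let the pieces alternate between $a$ and $b$. For $k=3$, the pair $(z_1,z_3)$ is the index of $a$ and $z_2$ is the index of $b$. A vertex that misses $z_3$ can read $b$, and a vertex that misses $z_2$ can read $a$. In general, when a path forgets one piece and learns the adjacent one, it can read one vector before the exchange and the other vector after it. A coordinate carried through the exchange then shows that the two are not orthogonal.

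\subsection{Construction for general $k$}

Fix $k\geq2$ and put $h=k-1$. Let $\Sigma_1,\dots,\Sigma_k$ be alphabets. A \emph{word} is an element $z\in\Sigma_1\times\dots\times\Sigma_k$. Its odd positions form the index of a vector $a(z)\in A$, and its even positions form the index of a vector $b(z)\in B$. Words thus correspond to the pairs in $A\times B$. We call $z$ a solution if $a(z),b(z)$ is one. Except in Section~\ref{sec:undirected}, every alphabet has size $q$, so Lemma~\ref{lem:transfer} applies with $E=k$.

A \emph{prefix} of length $j$ is an element of $\Sigma_1\times\dots\times\Sigma_j$, and a \emph{suffix} of length $j$ is an element of $\Sigma_{k-j+1}\times\dots\times\Sigma_k$. The empty string is $\Lambda$. For a prefix $u$, we write $u|_j$ for its first $j$ symbols and $u^-$ for $u$ without its last symbol. For a suffix $w$, we write $w|_j$ for its last $j$ symbols and $w^-$ for $w$ without its first symbol.

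A \emph{split} is a pair $(u,w)$ of a prefix and a suffix with $|u|+|w|=h$. It specifies every position except $|u|+1$. It therefore determines $b$ if that position is odd, and $a$ if it is even. Call the determined vector $\vect(u,w)$. Adjacent positions have different parities, which gives the following.

\begin{observation}\label{obs}
If $z=uw$ with $u$ and $w$ nonempty, then $\vect(u,w^-)$ and $\vect(u^-,w)$ are the vectors $a(z)$ and $b(z)$, in some order.
\end{observation}

The graph $G_0$ has a vertex for every split. It also has a \emph{gate} $(u,w,c)$ for every prefix $u$ and suffix $w$ with $|u|+|w|=h-1$ and every $c\in[d]$. This gate is adjacent to
\begin{itemize}
\item its \emph{left neighbors}, the splits $(u',w)$ with $(u')^-=u$ and $\vect(u',w)[c]=1$, and
\item its \emph{right neighbors}, the splits $(u,w')$ with $(w')^-=w$ and $\vect(u,w')[c]=1$.
\end{itemize}
Gates without neighbors are discarded.

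When a solution $z$ has been fixed, let $\ell(u)$ be the length of the longest common prefix of $u$ and $z$. Let $r(w)$ be the length of the longest common suffix of $w$ and $z$. Put $F(u,w)=r(w)-\ell(u)$.

\begin{theorem}\label{thm:base}
The graph $G_0$ has $O(kq^{k-1}d)$ edges and the following properties.
\begin{enumerate}
\item Suppose there is no solution. For every prefix $u$ of length $h$ and suffix $w$ of length at most $h$, there is a path of length $2|w|$ from $(u,\Lambda)$ to $(u|_{h-|w|},w)$. It passes each of its gates from a left neighbor to a right neighbor.
\item Suppose $z$ is a solution. Consider a gate $(u,w,c)$ and let $f=r(w)-\ell(u)$. Its left neighbors have $F\in\{f-1,f\}$, its right neighbors have $F\in\{f,f+1\}$, and the values $f-1$ and $f+1$ do not both occur.
\end{enumerate}
\end{theorem}

\begin{proof}
There are $kq^{k-1}$ splits, each of degree at most $2d$.

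For property 1, take $0\le i<|w|$. The word $u|_{h-i}\,w|_{i+1}$ is not a solution, so its two vectors are both $1$ in some coordinate $c$. By Observation~\ref{obs}, the gate $(u|_{h-i-1},w|_i,c)$ has $(u|_{h-i},w|_i)$ as a left neighbor and $(u|_{h-i-1},w|_{i+1})$ as a right neighbor.

For property 2, a left neighbor $(u',w)$ has $F=f-1$ if $u'$ is a prefix of $z$, and $F=f$ otherwise. A right neighbor $(u,w')$ has $F=f+1$ if $w'$ is a suffix of $z$, and $F=f$ otherwise. If both exceptional cases occur, then $z=u'w'$. Observation~\ref{obs} then gives $a(z)[c]=b(z)[c]=1$, a contradiction.
\end{proof}

\section{Lower bounds for Eccentricities}\label{sec:ecc}

The next theorem and Lemma~\ref{lem:transfer} give part 4 of Theorem~\ref{thm:lower}.

\begin{theorem}\label{thm:ecc}
For fixed $k\geq2$, in $q^{k-1}\poly(d)$ time we can build an undirected unweighted graph and a vertex set $S$ such that $\max_{s\in S}\ecc(s)$ is at most $2k-1$ if there is no solution, and at least $4k-3$ otherwise.
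\end{theorem}

\paragraph{Construction of the graph}
A \emph{state} consists of a multiset of nonempty prefixes and one possibly empty suffix, of total length at most $h$. Every split is a state, and there are $O(q^h)$ states.

Start from $G_0$ and add the remaining states as vertices. For each state $H$ of total length less than $h$, add a \emph{hub}. The hub is adjacent to $H$ and to every state obtained from $H$ by appending one symbol to one prefix or by adding a prefix of length one. Each state is adjacent to $O(k)$ hubs. Finally, attach a pendant vertex to every split $(\Lambda,w)$. Let $S$ be the set of splits $(u,\Lambda)$.

\paragraph{Case 1: there is no solution}
Take $(u,\Lambda)\in S$ and a state $X$ with suffix $w$. By Theorem~\ref{thm:base}, we reach $(u|_{h-|w|},w)$ in $2|w|$ edges. We then pass through $h-|w|$ hubs. Each time, we remove the last remaining symbol of $u$ and append the next missing symbol of the prefixes of $X$, if there is one. The total length never exceeds $h$. The prefixes of $X$ have at most $h-|w|$ symbols, so we end at $X$.

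Every state is thus within distance $2h$ of $(u,\Lambda)$. Every other vertex is adjacent to a state, so $\ecc((u,\Lambda))\le 2h+1=2k-1$.

\paragraph{Case 2: there is a solution $z$}
For a state with suffix $w$, let $F=r(w)-\max\ell(u)$, where the maximum is over its prefixes and is $0$ if there are none. The neighbors of the hub of $H$ have $F\in\{F(H)-1,F(H)\}$. By Theorem~\ref{thm:base}, the neighbors of a gate also differ by at most $1$ in $F$. States are never adjacent to each other, so two states $X,Y$ are at distance at least $2|F(X)-F(Y)|$.

The two splits consisting of the first $h$ symbols of $z$ and of its last $h$ symbols have $F=-h$ and $F=h$. The first is in $S$, and its distance to the pendant vertex of the second is at least $4h+1=4k-3$. \qed

\section{Diameter lower bounds}\label{sec:diam}

For Diameter, all pairs of vertices must be close when there is no solution. The three constructions below, with Lemma~\ref{lem:transfer}, give parts 1, 3 and 2 of Theorem~\ref{thm:lower}, in that order.

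\subsection{$3$ vs $5$ unweighted undirected construction}\label{sec:35}

\begin{theorem}\label{thm:35}
For $k=3$, in $q^2\poly(d)$ time we can build an undirected unweighted graph whose Diameter is at most $3$ if there is no solution, and at least $5$ otherwise.
\end{theorem}

\paragraph{Construction of the graph}
Write $a(z_1,z_3)$ and $b(z_2)$ for the vectors. The \emph{left} vertices are $s(z_1,z_2)$, $x(z_1,c,c')$ and $p(z_1)$, for all symbols and all $c,c'\in[d]$. The \emph{right} vertices are $t(z_2,z_3)$, $y(z_3,c,c')$ and $p'(z_3)$. The edges are as follows.
\begin{itemize}
\item $s(z_1,z_2)$ is adjacent to $x(z_1,c,c')$ if $b(z_2)[c]=1$.
\item $x(z_1,c,c')$ is adjacent to $y(z_3,c,c')$ if $a(z_1,z_3)$ is $1$ in both $c$ and $c'$.
\item $y(z_3,c,c')$ is adjacent to $t(z_2,z_3)$ if $b(z_2)[c']=1$.
\item For each $z_1$, the vertices $x(z_1,\cdot,\cdot)$ form a clique, and $p(z_1)$ is adjacent to all $x(z_1,\cdot,\cdot)$ and all $s(z_1,\cdot)$. The vertices $p(\cdot)$ form a clique.
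\item The same edges are placed on the right, with $z_3,y,p',t$ in place of $z_1,x,p,s$.
\end{itemize}
There are $O(q^2d^2+qd^4)$ edges.

\paragraph{Case 1: there is no solution}
Each left vertex is within distance $1$ of the clique $p(\cdot)$, so any two left vertices are within distance $3$. The same holds on the right.

Now take a left vertex $v$ with symbol $z_1$ and a right vertex $v'$ with symbol $z_3$. Let $z_2$ and $z_2'$ be their middle symbols, chosen arbitrarily for a vertex that has none. Choose a coordinate $c$ in which $a(z_1,z_3)$ and $b(z_2)$ are both $1$. Choose $c'$ likewise for $b(z_2')$. Then $v$ is equal or adjacent to $x(z_1,c,c')$. That vertex is adjacent to $y(z_3,c,c')$, which is equal or adjacent to $v'$.

\paragraph{Case 2: there is a solution $z$}
Suppose that a path of length at most $4$ joins $s=s(z_1,z_2)$ to $t=t(z_2,z_3)$. Its first and last edges do not change sides, so it changes sides exactly once, on an edge from some $x$ to some $y$. The left and right parts of the path each have length $1$ or $2$, and one of them has length $1$.

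Within the left side, the first symbol can change only along an edge between two vertices $p(\cdot)$. Reaching an $x$-vertex with another first symbol from $s$ therefore takes three edges. So $x=x(z_1,c,c')$ for some $c,c'$, and by symmetry $y=y(z_3,c,c')$. Hence $a(z)[c]=a(z)[c']=1$. An edge $sx$ gives $b(z)[c]=1$, and an edge $yt$ gives $b(z)[c']=1$. Either one is a contradiction. \qed

\subsection{$2k$ vs $4k-2$ unweighted directed construction}

\begin{theorem}\label{thm:directed}
For fixed $k\geq2$, in $q^{k-1}\poly(d)$ time we can build a directed unweighted graph whose Diameter is at most $2k$ if there is no solution, and at least $4k-2$ otherwise.
\end{theorem}

\paragraph{Construction of the graph}
Direct the edges of $G_0$ from left neighbors to gates and from gates to right neighbors. Add a \emph{source} for every prefix of length $h$ and a \emph{sink} for every suffix of length $h$.

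Every vertex $v$ now carries a prefix $u_v$ and a suffix $w_v$. Sources carry the empty suffix and sinks the empty prefix. Extend $u_v$ and $w_v$ arbitrarily to a prefix $\bar u_v$ and a suffix $\bar w_v$ of length $h$. Add the edges $v\to(\bar u_v,\Lambda)$ and $(\Lambda,\bar w_v)\to v$, omitting loops.

\paragraph{Case 1: there is no solution}
For any $v,v'$, go from $v$ to $(\bar u_v,\Lambda)$, then to $(\Lambda,\bar w_{v'})$ by Theorem~\ref{thm:base}, and then to $v'$. This takes at most $2h+2=2k$ edges.

\paragraph{Case 2: there is a solution $z$}
Let $f_v=r(w_v)-\ell(u_v)$, and define
\[
\Phi(v)=\begin{cases}
2f_v & \text{if $v$ is a split},\\
2f_v-1 & \text{if $v$ is a source, or a gate with a left neighbor having $F=f_v-1$},\\
2f_v+1 & \text{if $v$ is a sink or any other gate}.
\end{cases}
\]
By property 2 of Theorem~\ref{thm:base}, $\Phi$ increases by at most $1$ along each edge of $G_0$. The same is true of the added edges, because
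\[
\Phi((\bar u_v,\Lambda))\le-2\ell(u_v)\le\Phi(v)+1
\quad\text{and}\quad
\Phi(v)\le 2r(w_v)+1\le\Phi((\Lambda,\bar w_v))+1 .
\]
The source holding the first $h$ symbols of $z$ has $\Phi=-2h-1$. The sink holding its last $h$ symbols has $\Phi=2h+1$. The distance from the former to the latter is at least $4h+2=4k-2$. \qed

\subsection{$2h+10$ vs $4h$ unweighted undirected construction}\label{sec:undirected}

In an undirected graph, a vertex halfway between two suffixes must remember part of both. A path from a long prefix to such a vertex has to test several words at once, and this needs more symbols than a single word has. We make room by using alphabets that grow towards the middle of the word. One missing symbol then pays for many symbols that lie closer to the ends.

Let $p\geq1$, $h=2p$, $k=2p+1$ and $J=2^h$. For $1\le i\le p+1$ put
\[
\sigma_i=(J+1)^{i-1},\qquad \tau_i=\sigma_1+\dots+\sigma_i,\qquad \tau_0=0,
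\]
so that $\sigma_i=1+J\tau_{i-1}$. Position $j$ gets an alphabet of size $q^{\sigma_{\min(j,\,k+1-j)}}$. There are $q^E$ words, where $E=2\tau_p+\sigma_{p+1}=2^{O(h^2)}$.

\begin{theorem}\label{thm:undirected}
For fixed even $h\geq 2$, in $q^{E-1}\poly(d)$ time we can build an undirected unweighted graph whose Diameter is at most $2h+10$ if there is no solution, and at least $4h$ otherwise.
\end{theorem}

The gap is $2-10/(h+5)$. Taking an even $h\geq10/\eps$ and $\delta=1/E$ gives part 2 of Theorem~\ref{thm:lower}.

\paragraph{States}
In this subsection a \emph{state} is a pair $(P,Q)$, where $P$ is a set of nonempty prefixes and $Q$ is a set of nonempty suffixes, all of length at most $h$. Both sets are closed under taking nonempty truncations. Two members of a state are \emph{comparable} if they lie in the same set and one is a truncation of the other. We require:
\begin{enumerate}
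\item[(S1)] any two incomparable members have total length at most $h$;
\item[(S2)] for each $s$, at most $2^{h-s}$ members have length $s$.
\end{enumerate}
By (S2), a state has fewer than $J$ members. A \emph{leaf} is a member that is not a proper truncation of another member.

\begin{lemma}\label{lem:count}
There are $O(q^{E-1})$ states, and they can be listed in this time.
\end{lemma}

\begin{proof}
A state is determined by its leaves, which are pairwise incomparable. There are $O(1)$ ways to choose their number, their lengths, and which of them are prefixes. Fix these choices, and let $s$ be the largest length. A prefix or suffix of length $i\le p$ can be chosen in $q^{\tau_i}$ ways.

If $s\le p$, there are at most $q^{J\tau_p}=q^{\sigma_{p+1}-1}\le q^{E-1}$ choices for the leaves.

If $s>p$, put $i=k-s$, so that $1\le i\le p$. A longest leaf can be chosen in $q^{E-\tau_i}$ ways. By (S1), every other leaf has length at most $i-1$. The number of choices is at most $q$ to the power $E-\tau_i+J\tau_{i-1}\le E-\sigma_i+J\tau_{i-1}=E-1$.
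\end{proof}

\paragraph{Construction of the graph}
The graph is bipartite, with the states on one side and \emph{connectors} on the other. Each state $H=(P,Q)$ has the following connectors.
\begin{itemize}
\item A \emph{prefix hub}. It is adjacent to every state $(P\cup P^+,Q)$ in which each $u\in P^+$ has $u^-\in P\cup\{\Lambda\}$. The set $P^+$ may be empty.
\item A \emph{prefix gate} $(H,u,\Gamma)$ for every $u\in P$ with $p\le|u|\le h-1$ and every set $\Gamma$ of at most $J$ pairs $(w,c)$, where $w\in Q\cup\{\Lambda\}$, $|u|+|w|=h-1$ and $c\in[d]$. It is adjacent to
\begin{enumerate}
\item[(i)] every state $(P\cup\{u'\},Q)$ with $(u')^-=u$ and $\vect(u',w)[c]=1$ for all $(w,c)\in\Gamma$;
\item[(ii)] every state $(P,Q\cup Q^+)$ in which each $w'\in Q^+$ has a pair $((w')^-,c)\in\Gamma$ with $\vect(u,w')[c]=1$. The set $Q^+$ may be empty.
\end{enumerate}
\item A \emph{suffix hub} and \emph{suffix gates}, defined by exchanging the roles of prefixes and suffixes.
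\end{itemize}
Every connector of $H$ is adjacent to $H$, so none is isolated. If a state $X$ is adjacent to a connector of $H$, then all members of $H$ are members of $X$. Hence $X$ has $O(d^J)$ neighbors, and they can be found in $\poly(d)$ time. By Lemma~\ref{lem:count}, the construction takes $q^{E-1}\poly(d)$ time.

\paragraph{Case 1: there is no solution}
Call a move between two states with a common connector a \emph{step}. We show that any two states $X,Y$ are at most $h+4$ steps apart. Every connector is adjacent to a state, so the Diameter is then at most $2(h+4)+2$.

First delete all leaves of $X$. This takes one step through a prefix hub and one through a suffix hub. Call the result $X^\circ=(P,Q)$. Each of its members of length $s$ has its own extension of length $s+1$ in $X$, so it has at most $2^{h-s-1}$ members of length $s$. Obtain $Y^\circ=(P',Q')$ from $Y$ in the same way. Now any collection of members of $X^\circ$ and $Y^\circ$ satisfies (S2). It remains to go from $X^\circ$ to $Y^\circ$ in $h$ steps.

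Let $\lambda$ and $\lambda'$ be the largest lengths in $P$ and $P'$, taken to be $0$ for an empty set. We may assume $\lambda\geq\lambda'$. By (S1), the members of $Q$ have length at most $h-\lambda$, and those of $Q'$ have length at most $h-\lambda'$. Write $P|_s$ for the set of members of $P$ of length at most $s$, and similarly for the other sets. We follow three sequences:
\begin{align*}
&(P,\ Q|_{h-\lambda-t}\cup Q'|_t) && t=0,1,\dots,h-\lambda,\\
&(P|_j,\ Q'|_{h-j}) && j=\lambda,\lambda-1,\dots,\lambda',\\
&(P|_{\lambda'-t}\cup P'|_t,\ Q') && t=0,1,\dots,\lambda'.
\end{align*}
The first starts at $X^\circ$, each ends where the next begins, and the last ends at $Y^\circ$. There are $h$ moves in total. In each listed pair, a member taken from $X^\circ$ and a member taken from $Y^\circ$ have total length at most $h$. So (S1) holds, and all the pairs are states.

In the first sequence, the states for $t$ and $t+1$ share the suffix hub of $(P,\,Q|_{h-\lambda-t-1}\cup Q'|_t)$. In the third, they share the prefix hub of $(P|_{\lambda'-t-1}\cup P'|_t,\,Q')$.

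Now consider the move from $j$ to $j-1$ in the second sequence, and let $H=(P|_{j-1},Q'|_{h-j})$. Let $Q^+$ be the set of members of $Q'$ of length $h-j+1=k-j$.
\begin{itemize}
\item Suppose $j>p$. By (S1), $P$ has exactly one member $u'$ of length $j$. For each $w'\in Q^+$, the word $u'w'$ is not a solution. Choose a coordinate $c(w')$ in which both of its vectors are $1$, and let $\Gamma=\{((w')^-,c(w')):w'\in Q^+\}$. By Observation~\ref{obs}, the prefix gate $(H,(u')^-,\Gamma)$ is adjacent to the state for $j$ by rule (i), and to the state for $j-1$ by rule (ii).
\item Suppose $j\le p$. Then $k-j>p$, so $|Q^+|\le1$ by (S1). If $|Q^+|=1$, the mirror image of the previous argument gives a common suffix gate. If $Q^+$ is empty, both states are adjacent to the prefix hub of $H$.
\end{itemize}

\paragraph{Case 2: there is a solution $z$}
Define $F(P,Q)=\max_{w\in Q}r(w)-\max_{u\in P}\ell(u)$, where a maximum over the empty set is $0$. We claim that a step changes $F$ by at most $1$.

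The neighbors of the prefix hub of $H$ have $F\in\{F(H)-1,F(H)\}$. Next consider a prefix gate $(H,u,\Gamma)$. A neighbor of type (i) has $F\in\{F(H)-1,F(H)\}$, and the smaller value requires its $u'$ to be a prefix of $z$. A neighbor of type (ii) has $F\in\{F(H),F(H)+1\}$, and the larger value requires some $w'\in Q^+$ to be a suffix of $z$.

Suppose both extreme values occur. Since $|u'|+|w'|=k$, we have $z=u'w'$. Rule (ii) gives a pair $((w')^-,c)\in\Gamma$ with $\vect(u,w')[c]=1$. Rule (i) gives $\vect(u',(w')^-)[c]=1$. By Observation~\ref{obs}, this contradicts that $z$ is a solution. Suffix hubs and suffix gates are symmetric, so the claim follows.

The nonempty prefixes of $z$ of length at most $h$ form a state with $F=-h$. Its nonempty suffixes of length at most $h$ form a state with $F=h$. These states are at least $2h$ steps apart, that is, at distance at least $4h$. \qed

\section{Algorithms from a subquadratic algorithm for OV}\label{sec:alg}

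Throughout this section we assume that OV can be solved in $O(N^{2-\delta_0}d^{c})$ time, where $0<\delta_0\le1\le c$. Fix
\[
\kappa=\lceil16c/\delta_0\rceil,\qquad \eps_0=\frac1{20\kappa}.
\]
The input graph is undirected and has nonnegative weights. We may assume that it is connected: otherwise the answer is infinite, or $S$ and $T$ lie in one component. As in \cite{CLR14}, we replace each vertex by a path of zero-weight edges so that all degrees are at most $3$. This preserves distances and gives $n=\Theta(m)$.

\subsection{Algorithm overview}

We can afford shortest-path computations from $n^{1-1/\kappa}$ random vertices. They beat the threshold unless both ends of the relevant path are far from the sample. In that case both ends have large balls that contain very few vertices.

Each of the three thresholds is exactly the point at which two such balls cover a path of the length to be tested. Slightly beyond the threshold, a short piece in the middle of the path is left uncovered. On that piece we can tolerate a large constant stretch, so small labels suffice to bridge it. Finding a far pair then amounts to finding two small disjoint sets, which is an OV instance.

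\subsection{Small labels}

We use the following form of the Thorup--Zwick construction, in which $L(v)$ is the bunch of $v$ together with its pivots.

\begin{theorem}[\cite{TZ05}]\label{thm:tz}
For fixed $\kappa$, with high probability one can compute in $\tO(mn^{1/\kappa})$ time a set $L(v)$ of $\tO(n^{1/\kappa})$ vertices for each vertex $v$, together with their distances from $v$, such that the following holds. Any two vertices $y,y'$ have some $w\in L(y)\cap L(y')$ with $\dist(y,w)+\dist(w,y')\le(2\kappa-1)\dist(y,y')$.
\end{theorem}

Put each vertex into a set $Z$ independently with probability $n^{-1/\kappa}$. Let $\rho(v)=\dist(v,Z)$ and $\Ball(v)=\{y:\dist(v,y)<\rho(v)\}$. With high probability, $|Z|=O(n^{1-1/\kappa})$ and every ball has $O(n^{1/\kappa}\log n)$ vertices. We compute all distances from $Z$ in $\tO(n^{2-1/\kappa})$ time.

\begin{lemma}\label{lem:labels}
In $\tO(n^{1+2/\kappa})$ further time we can compute, for every vertex $v$, a set $W(v)$ of $\tO(n^{2/\kappa})$ vertices and numbers $g_v(w)\geq\dist(v,w)$ for $w\in W(v)$, such that
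\[
\tilde d(u,v):=\min_{w\in W(u)\cap W(v)}\bigl(g_u(w)+g_v(w)\bigr)
\]
satisfies
\[
\dist(u,v)\le\tilde d(u,v)\le\dist(u,v)+2\kappa\max\{0,\ \dist(u,v)-\rho(u)-\rho(v)\}.
\]
\end{lemma}

\begin{proof}
Consider the paths from $v$ whose vertices all lie in $\Ball(v)$, except possibly the last. Let $N(v)$ be the set of their endpoints, and let $\hat d(v,y)$ be the length of the shortest such path to $y$. Degrees are at most $3$, so $|N(v)|=\tO(n^{1/\kappa})$, and a truncated run of Dijkstra's algorithm finds these values. Define
\[
W(v)=\bigcup_{y\in N(v)}L(y),\qquad
g_v(w)=\min_{y\in N(v):\,w\in L(y)}\bigl(\hat d(v,y)+\dist(y,w)\bigr).
\]
The bounds on size and time follow, and so does $\tilde d\geq\dist$.

Fix a shortest path from $u$ to $v$. Let $y$ be its first vertex outside $\Ball(u)$, or $v$ if there is none. Let $y'$ be its last vertex outside $\Ball(v)$, or $u$ if there is none.

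If $y$ comes strictly before $y'$, then $\dist(u,y)\geq\rho(u)$ and $\dist(y',v)\geq\rho(v)$. Hence $\dist(y,y')\le\dist(u,v)-\rho(u)-\rho(v)$. Otherwise every vertex after $y$ lies in $\Ball(v)$, and we reset $y'=y$.

In both cases $y\in N(u)$ and $y'\in N(v)$, with $\hat d(u,y)=\dist(u,y)$ and $\hat d(v,y')=\dist(v,y')$. The vertex $w$ that Theorem~\ref{thm:tz} gives for $y,y'$ shows that $\tilde d(u,v)\le\dist(u,v)+(2\kappa-2)\dist(y,y')$.
\end{proof}

\subsection{Finding far pairs with OV}

\begin{lemma}\label{lem:far}
Let $r_1,r_2>0$ and $R=r_1+r_2$. Let $U$ be a set of vertices with $\rho\geq r_1$, and $U'$ a set of vertices with $\rho\geq r_2$. In $\tO(n^{2-\delta_0/4})$ time we can mark a subset of $U$ so that, with high probability:
\begin{enumerate}
\item every $u\in U$ at distance at least $3R/2$ from some vertex of $U'$ is marked;
\item every marked vertex is at distance more than $(1+\eps_0)R$ from some vertex of $U'$.
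\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=1.1(1+\eps_0)R$. For $u\in U$ and $v\in U'$ define subsets of $V\times\{0,\dots,10\}$ by
\begin{align*}
A_u&=\{(w,i): w\in W(u),\ g_u(w)\le i\Delta/10\},\\
B_v&=\{(w,i): w\in W(v),\ g_v(w)\le(11-i)\Delta/10\}.
\end{align*}
If $\dist(u,v)\le(1+\eps_0)R$, then Lemma~\ref{lem:labels} gives $\tilde d(u,v)\le(1+\eps_0)R+2\kappa\eps_0R\le\Delta$. Take $w$ attaining $\tilde d(u,v)$, and let $i=\lceil10g_u(w)/\Delta\rceil$. Then $(w,i)\in A_u\cap B_v$. Conversely, if the two sets intersect, then $\dist(u,v)\le1.1\Delta<3R/2$. It therefore suffices to mark exactly those $u$ for which $A_u$ is disjoint from some $B_v$.

All these sets have size at most $s=\tO(n^{2/\kappa})$. Map their elements independently at random to $d=2s^2$ coordinates, and replace each set by the indicator vector of its image. Intersecting sets give non-orthogonal vectors. A fixed pair of disjoint sets gives orthogonal vectors with probability at least $1/2$. We repeat this $O(\log n)$ times, and in each repetition we mark every $u$ whose vector has an orthogonal partner.

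To find those vectors, cut both lists into $O(\sqrt n)$ groups of size $O(\sqrt n)$. For each pair of groups, run the OV algorithm on the unmarked vectors of the first group and all vectors of the second. If there is a solution, locate its first vector by halving, mark it, and repeat. Each search either marks a new vertex or finishes a pair of groups. So there are $\tO(n)$ calls in all, including repetitions that reduce the error. They take $\tO(n\cdot n^{1-\delta_0/2}d^c)$ time, and $d^c=\tO(n^{4c/\kappa})\le\tO(n^{\delta_0/4})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:equiv}}

\paragraph{(a) implies (b), (c) and (d).}
Let $X$ be the value to be estimated, attained as $X=\dist(u,v)$. For Eccentricities $X=\ecc(u)$, and the algorithm treats all $u$ at once. For $S$-$T$ Diameter, $u\in S$ and $v\in T$. We may assume $X>0$. We collect several lower bounds on $X$ and return the largest.

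The first bound $X_1\le X$ comes from the sample. Let $z_u$ denote a vertex of $Z$ nearest to $u$.
\begin{itemize}
\item For Diameter, $X_1=\max_{z\in Z}\ecc(z)$. Then $X_1\geq X-\min\{\rho(u),\rho(v)\}$.
\item For Eccentricities, $X_1$ is the larger of $\ecc(z_u)-\rho(u)$ and $\max_{z\in Z}\dist(u,z)$. Then $X_1\geq X-\min\{2\rho(u),\rho(v)\}$.
\item For $S$-$T$ Diameter, run Dijkstra's algorithm from the nearest vertex of $S$ and the nearest vertex of $T$ to each $z\in Z$. Let $X_1$ be the largest $S$-$T$ distance seen. One of these sources lies in $S$ within $2\rho(u)$ of $u$, and one lies in $T$ within $2\rho(v)$ of $v$. So $X_1\geq X-2\min\{\rho(u),\rho(v)\}$.
\end{itemize}
Set $(\alpha_1,\alpha_2)$ to $(\frac13,\frac13)$, $(\frac15,\frac25)$ and $(\frac14,\frac14)$ in the three cases, and let $\alpha=\alpha_1+\alpha_2$. Then $1/\alpha$ is the threshold we want to beat, $\alpha\le2/3$, and in every case
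\begin{equation}\label{eq}
X_1\geq X-(1-\alpha)\min\{\rho(u)/\alpha_1,\ \rho(v)/\alpha_2\}.
\end{equation}

For the other bounds, compute in near-linear time a number $X_0$ with $X_0/4\le X\le X_0$. For Diameter and Eccentricities, twice the Eccentricity of any one vertex will do. For $S$-$T$ Diameter, take three times the $3$-approximation of \cite{BRSVW18}, which runs Dijkstra's algorithm from one vertex of $S$ and one of $T$.

Let $\eta=\eps_0/4$. For each of the $O(1)$ values $x=(1-\eta)^iX_0\geq X_0/8$ with $i\geq0$, apply Lemma~\ref{lem:far} with $r_1=\alpha_1x$ and $r_2=\alpha_2x$. Let $U$ and $U'$ contain all vertices with $\rho\geq r_1$ and $\rho\geq r_2$ respectively, restricted to $S$ and $T$ in the case of $S$-$T$ Diameter. A marked vertex shows that $(1+\eps_0)\alpha x$ is a lower bound on its own Eccentricity and on the Diameter, or on the $S$-$T$ Diameter. Record this bound.

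If the minimum in \eqref{eq} is at most $(1-\eta)X$, then
\[
X_1\geq\bigl(\alpha+(1-\alpha)\eta\bigr)X\geq(1+\eps_0/8)\alpha X.
\]
Otherwise, consider a value $x$ with $(1-\eta)^2X<x\le(1-\eta)X$. For this value, $u\in U$ and $v\in U'$. Also $\dist(u,v)=X\geq x=R/\alpha\geq3R/2$. So $u$ is marked, and the recorded bound is at least $(1+\eps_0)(1-\eta)^2\alpha X\geq(1+\eps_0/8)\alpha X$.

In both cases the ratio is at most $1/((1+\eps_0/8)\alpha)$, a constant below the threshold. The total time is $\tO(m^{2-1/\kappa})$.

\paragraph{Each of (b), (c) and (d) implies (a).}
These are the known reductions, and they produce unweighted graphs. We recall them using $k=2$ and Lemma~\ref{lem:transfer}. For (c), Theorem~\ref{thm:ecc} gives the gap $3$ versus $5$. For (d), let $S$ and $T$ be the splits $(u,\Lambda)$ and $(\Lambda,w)$ of $G_0$. Theorem~\ref{thm:base} gives the gap $2$ versus $4$. For (b), add two adjacent vertices to $G_0$, join both to all gates, and join one to all of $S$ and the other to all of $T$. The Diameter is then at most $2$ if there is no solution, and at least $3$ otherwise. \qed

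\medskip
Corollary~\ref{cor} follows. By parts 1 and 2 of Theorem~\ref{thm:lower}, either algorithm in its statement refutes the OV conjecture, and Theorem~\ref{thm:equiv} then applies.

\end{document}
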